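\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
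\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{On Borcherds lifts, Stark units and the Shimura class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a newform $g$ of weight $k\geq 1$ and a weakly holomorphic form $h$ of weight $2-k$ we attach, for every large prime $p$, a Galois cohomology class for the adjoint of $g$. Like a Borcherds product, it has a divisor given by the principal part of $h$. We prove that its reduction modulo a Taylor--Wiles prime $N$ is the pairing of $h(z)g(Nz)$ with the Shimura class. In weight at least two this is an exact analogue of the conjecture of Harris--Venkatesh. In weight one it applies to all newforms, including the icosahedral ones, and the class is an algebraic number of known factorization times a $p$-adic power of the Stark unit.
\end{abstract}

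\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Harris and Venkatesh \cite{HV} predicts that the Shimura class, evaluated on a product of two weight one forms, gives the reduction of a Stark unit. In this paper we let one of the two forms have a pole, and we prove a reciprocity law which holds in every weight and needs no dihedral hypothesis. In weight one it brings in algebraic numbers with prescribed divisor, the Stark unit being the case where the divisor is zero.

Let $g=\sum a_nq^n$ be a cuspidal newform of weight $k\geq1$, level $d$ and nebentype $\chi$, and let $g^*=\sum \overline{a_n}q^n$. We assume $d\geq5$, which is automatic for $k\leq 2$. Let $L$ be a number field containing the $a_n$. For a prime $\fp$ of $L$ above $p$, let $\cO$ be the completion of $\cO_L$ at $\fp$ and let $\rho:G_\Q\to\GL_2(\cO)$ be the representation attached to $g$. We fix a decomposition group at each prime. For $\ell\nmid dp$ we put $\varphi_\ell=\rho(\Frob_\ell)$, with $\Frob_\ell$ the arithmetic Frobenius, so that $\tr\varphi_\ell=a_\ell$. Let $M=M_2(\cO)$ with the conjugation action of $G_\Q$, and let $\Ad\subset M$ be the submodule of trace zero.

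We write $\cU$ for the module of classes in $H^1(\Q,M(1))$ which are unramified almost everywhere, lie in the Bloch--Kato subgroup $H^1_f$ at $p$, and restrict to zero at the primes dividing $d$. For $\ell\nmid dp$, restriction to inertia gives a map
$$\ord_\ell:\cU\longrightarrow M^{\Frob_\ell=1}.$$
It is normalised so that the local Kummer class of $x\otimes m$, for $x\in\Q_\ell^\times$ and $m\in M^{\Frob_\ell=1}$, has image $v_\ell(x)m$. We call $(\ord_\ell\xi)_\ell$ the \emph{divisor} of $\xi$. If $N\nmid dp$ is prime and $\ord_N\xi=0$, the Frobenius-invariant functional $m\mapsto\tr(m\varphi_N^{-1})$ sends the restriction of $\xi$ at $N$ to an element
$$\red_N(\xi)\in H^1(\F_N,\cO(1))=\F_N^\times\otimes\cO .$$

When $k=1$ we take $L$ large enough to realise the Artin representation $\rho$, and we let $E$ be the field it cuts out. For large $p$, Kummer theory then identifies $\cU$ with the set of elements of $(E^\times\otimes M)^{\Gal(E/\Q)}$ which are units above $dp$. The space
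$$U_g=(\cO_E^\times\otimes M_2(L))^{\Gal(E/\Q)}$$
is a line over $L$, by Dirichlet's theorem. We fix a basis $u$ of it, the \emph{Stark unit}.

Let $\cW$ be the group of weakly holomorphic forms $h=\sum c(n)q^n$ of weight $2-k$, level $d$ and nebentype $\chi^{-1}$, with coefficients in $\cO_L$, such that $h$ is holomorphic at the cusps of $X_0(d)$ other than $\infty$, and $c(-n)=0$ whenever $n>0$ and $\gcd(n,d)>1$. Let $n_h\geq0$ be the order of the pole of $h$. For a prime $N>n_h$ not dividing $d$, put
$$G_N(h)=\mathrm{Tr}^{Nd}_{N}\big(h(z)g(Nz)\big),$$
the trace from level $\Gamma_0(Nd)$ to level $\Gamma_0(N)$. Suppose that $N\equiv1\pmod{p^t}$, and choose a surjection $\log:\F_N^\times\to\Z/p^t\Z$. This choice defines the \emph{Shimura class} $\fS$. The weight two form $G_N(h)$ may have a pole, but it has no residue, and so it has a well-defined pairing $\langle G_N(h),\fS\rangle\in\cO/p^t$ (see \S\ref{sec_pairings}, where signs are fixed). We say that $N$ is a \emph{Taylor--Wiles prime of level $t$} if in addition $\varphi_N$ has distinct eigenvalues modulo $\fp$.

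If $k=1$ then $g^*\in\cW$, and the conjecture, written for the form $g^*$, reads as follows.

\begin{conj}[\cite{HV}; see also {\cite[Conjecture 1.1]{DHRV}}]\label{conj_HV}
Let $k=1$. There is $c\in L$ such that, for all but finitely many $\fp$, all $t$ and all Taylor--Wiles primes $N$ of level $t$,
$$\langle G_N(g^*),\fS\rangle=c\cdot\log(\red_N(u)).$$
\end{conj}

For dihedral forms it was proved under ramification hypotheses by Darmon--Harris--Rotger--Venkatesh \cite{DHRV}, and up to sign under weaker ones (with $p^2\nmid N-1$) by Lecouturier \cite{Lec}. Zhang \cite{Zha} proved it for all imaginary dihedral forms. Each of these proofs uses the quadratic field attached to $g$. Our main result concerns every $g$ and every $h$. For $\ell\nmid dp$, define
\begin{equation}\label{eq_Z}
Z_\ell(h)=\sum_{j\geq1}\Big(\sum_{m\geq1}c(-\ell^jm)\,a_m\Big)\varphi_\ell^{\,j}\ \in M^{\Frob_\ell=1}.
\end{equation}
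The sums are finite, and $Z_\ell(h)=0$ for $\ell>n_h$.

\begin{thm}\label{thm_main}
There is a constant $p_g$ with the following property. Let $h\in\cW$, and let $\fp$ lie above a prime $p>\max(p_g,n_h)$. Then there is a unique class $\Psi(h)\in\cU$ such that
\begin{equation}\label{eq_div}
\ord_\ell\Psi(h)=Z_\ell(h)\qquad\text{for all primes }\ell\nmid dp,
\end{equation}
and such that, for all $t\geq 1$ and all Taylor--Wiles primes $N$ of level $t$, we have in $\cO/p^t$
\begin{equation}\label{eq_main}
\langle G_N(h),\fS\rangle=\log(\red_N(\Psi(h))).
\end{equation}
If $k\geq2$, then $\Psi(h)$ is determined by \eqref{eq_div} alone. If $k=1$, then
$$\Psi(h)=\xi_h+e_\fp(h)\cdot u$$
in additive notation, where $\xi_h\in(E^\times\otimes M_2(L))^{\Gal(E/\Q)}$ does not depend on $\fp$, and $e_\fp(h)\in\cO$. Moreover, $\Psi(g^*)\in\cO^\times\cdot u$.
\end{thm}

We think of $\Psi(h)$ as a Borcherds lift of $h$. There are enough such lifts to reach every prime $\ell\nmid d$ (Remark \ref{rem_enough}). Here are two consequences in which only motivic classes appear, with no undetermined constant or sign.

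\begin{cor}\label{cor_elliptic}
Let $g$ be the newform of a semistable elliptic curve $\mathcal E/\Q$, take $L=\Q$, and let $h\in\cW$. There is a class $z_h\in H^3_{\mathcal M}(\mathcal E\times\mathcal E,\Q(2))$ whose $p$-adic regulator in $H^1(\Q,\Ad(1))$, again written $z_h$, satisfies
$$\langle G_N(h),\fS\rangle=\log(\red_N(z_h))+\frac{a_N}{2}\sum_{n\geq1}c(-n)\,a_n\log(n)$$
for all but finitely many $p$, all $t$ and all Taylor--Wiles primes $N$ of level $t$.
\end{cor}

\begin{cor}\label{cor_one}
Let $g$ be any cuspidal newform of weight one, let $h\in\cW$ and let $p>\max(p_g,n_h)$. For any two Taylor--Wiles primes $N,N'$ of level $t$,
$$\det\begin{pmatrix}\langle G_N(h),\fS\rangle&\log(\red_N(u))\\ \langle G_{N'}(h),\fS\rangle&\log(\red_{N'}(u))\end{pmatrix}
=\det\begin{pmatrix}\log(\red_N(\xi_h))&\log(\red_N(u))\\ \log(\red_{N'}(\xi_h))&\log(\red_{N'}(u))\end{pmatrix}.$$
\end{cor}

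\begin{rem}
We do not prove Conjecture \ref{conj_HV}. The case $h=g^*$ of Theorem \ref{thm_main} gives its identity for every $g$, with a constant $c_\fp\in\cO^\times$ independent of $N$ and $t$. The conjecture says in addition that the $c_\fp$ come from a single element of $L$, and our method does not show this. We expect more generally that the $e_\fp(h)$ come from a single element of $L$ for each $h\in\cW$. In weight $k\geq2$ there is no such ambiguity.
\end{rem}

\begin{rem}
The link between derived Hecke operators and Galois deformations is due to Venkatesh \cite{Ven} and Galatius--Venkatesh \cite{GV}, building on \cite{CG}. In weight one it appears in \cite[\S4]{HV}, which sketches a proof that the vanishing of $\langle G_N(g^*),\fS\rangle$ modulo $\fp$ implies that of $\log(\red_N(u))$, assuming an $R=T$ theorem. We start from the same mechanism. Tame deformations of newforms were used earlier by de Shalit \cite{dS}, and Darmon--Lauder--Rotger \cite{DLR} computed first order $p$-adic deformations of weight one forms by class field theory. Pairing against principal parts is Borcherds' idea \cite{Bor}.

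The archimedean counterpart of Theorem \ref{thm_main} for imaginary dihedral forms of weight one is the work of Duke--Li \cite{DL}, Ehlen \cite{Ehl} and Viazovska \cite{Via}, where the regularised Petersson product plays the role of $\fS$. Duke and Li also give numerical evidence in an octahedral case.
\end{rem}

The proof is easiest to describe when $k\geq2$. We deform an $N$-stabilisation of $g$ to an eigenform $F$ over the dual numbers, with nebentype $\chi\cdot(1+\eps\log)$. The derivative of $F$ trivialises the Shimura class, so the left-hand side of \eqref{eq_main} becomes a sum of residues of $hF$ at the cusps. These residues are combinations of derivatives of Hecke eigenvalues, and the matrices $Z_\ell(h)$ come from differentiating Euler factors. Global reciprocity turns the resulting sum over the primes $\ell$ into a single local symbol at $N$. Two cusps contribute, and their sum is the right-hand side of \eqref{eq_main}. In weight one the deformation is obstructed, and we cancel the obstruction with a second prime. The multiple of $u$ enters at that point.

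Section \ref{sec_def} constructs the pairing and the deformation, and applies reciprocity; its main result is Theorem \ref{thm_reciprocity}. In \S\ref{sec_residues} we add up the contributions of the cusps. We treat weight at least two in \S\ref{sec_high} and weight one in \S\ref{sec_one}.

\section{First order deformations and pairings}\label{sec_def}

We choose $p_g$ so that for $p>p_g$ we have $p>k+3$ and $p>d$, the prime $p$ is unramified in $L$, and $\rho$ is absolutely irreducible modulo $\fp$. We shall increase $p_g$ a finite number of times, always independently of $h$, $t$ and $N$. Throughout, $h\in\cW$ satisfies $n_h<p$.

Fix $t\geq 1$, put $A=W(\overline{\F}_p)/p^t$, and embed $\cO/p^t$ in $A$. Let $A[\eps]$ be the ring of dual numbers. The letter $Q$ denotes a product of distinct Taylor--Wiles primes of level $t$. Each prime $N\mid Q$ is larger than $p$ and equals $1$ in $A$. For each such $N$ we choose an ordering $(\alpha_N,\beta_N)$ of the eigenvalues of $\varphi_N$ in $A$, and we put $r_N=\beta_N/\alpha_N$. Thus $\alpha_N\beta_N=\chi(N)$, and $1-r_N$ is a unit.

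\subsection{Pairings}\label{sec_pairings}

Let $X_Q$ and $\widetilde X_Q$ be the compact modular curves over $A$ of levels $\Gamma_1(d)\cap\Gamma_0(Q)$ and $\Gamma_1(dQ)$. We write $X$ for $X_Q$ when $Q=1$. The covering $\widetilde X_Q\to X_Q$ is Galois with group $\Delta=(\Z/Q\Z)^\times$. It is \'etale, also at the cusps, because $d\geq5$ and $Q$ is squarefree. Let $D$ be the cuspidal divisor on any of these curves, so that cusp forms of weight $k$ are sections of $\omega^k(-D)$. We identify a weight two form $f$ with the differential $f\,dq/q$. For a cusp form $f$, put
$$\{h,f\}=\sum_{n\geq1}c(-n)\,a_n(f).$$
This is the constant term of $hf$. It only involves integers $n$ prime to $dpQ$. The residue theorem on $X_0(d)$ gives $\{h,g\}=0$.

For $J\mid Q$, choose $\gamma_J\in\SL_2(\Z)$ congruent to $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ modulo $J$ and to the identity modulo $dQ/J$. For a form $f$ on $\widetilde X_Q$, define
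$$s_Jf=\sum_{j\bmod J}f\,\big|\,\gamma_J\left(\begin{smallmatrix}1&j\\0&1\end{smallmatrix}\right).$$
Then $s_J=U_Jw_J$, where $w_J$ is the Atkin--Lehner operator given by $\gamma_J\left(\begin{smallmatrix}J&0\\0&1\end{smallmatrix}\right)$. Normalising powers of $J$ play no role, since $J=1$ in $A$. On $X_Q$ we have $s_J=\prod_{N\mid J}s_N$, and $1+s_N$ is the trace to $X_{Q/N}$ followed by pullback. We shall use classical identities between such operators over $A$. They hold in high weight by lifting to characteristic zero, and hence in any weight after multiplying by a power of $E_{p-1}$ whose $q$-expansion is $1$ modulo $p^t$.

Write $V_Jf(z)=f(Jz)$. The relations $s_Ng=g$ and $s_NV_Ng=\chi(N)^{-1}a_Ng-V_Ng$ show that the operators $s_J$ preserve the span of the oldforms $V_{J'}g$ for $J'\mid Q$. Put
$$f_Q=\prod_{N\mid Q}(1-\beta_NV_N)\,g .$$
Then $U_Nf_Q=\alpha_Nf_Q$. Since $s_N(1-\beta_NV_N)g=(-r_N+\beta_NV_N)g$, we have
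\begin{equation}\label{eq_old}
(1+s_N)f_Q=(1-r_N)f_{Q/N},\qquad a_1(s_Jf_Q)=\prod_{N\mid J}(-r_N).
\end{equation}

Let $w=[\Gamma_0(d):\pm\Gamma_1(d)]$, which is a unit in $A$. The cusps of $X_0(dQ)$ above the cusp $\infty$ of $X_0(d)$ are the $\gamma_J\infty$ for $J\mid Q$. The cusp $\gamma_J\infty$ has width $J$, and it has $w$ preimages in $X_Q$, permuted by the diamond operators modulo $d$. We lift these preimages to $\widetilde X_Q$ as diamond translates, modulo $d$, of $\gamma_J\infty$.

\begin{lem}\label{lem_res}
Let $f$ be a cusp form of weight $k$ on $\widetilde X_Q$ on which $(\Z/d\Z)^\times$ acts by $\chi$. At each of the $w$ chosen points above $\gamma_J\infty$, the residue of $hf$ is $\{h,s_Jf\}$. If $f$ is in the span of the $V_{J'}g$, then all the residues of $hf$ vanish.
\end{lem}
\begin{proof}
The product $hf$ is invariant under $(\Z/d\Z)^\times$, so we may work at $\gamma_J\infty$. A local parameter there is $q^{1/J}$, so the residue is $J$ times the constant term of $(hf)|\gamma_J=h\cdot(f|\gamma_J)$. This is the constant term of $h\cdot s_Jf$. For the last assertion, we have $\{h,g\}=0$, and $\{h,V_{J'}g\}=0$ for $J'>1$ because then $J'>n_h$.
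\end{proof}

Let $\lambda:\Delta\to A$ be a homomorphism. The covering $\widetilde X_Q\to X_Q$ and $\lambda$ define a class $\fS_\lambda\in H^1(X_Q,\cO_{X_Q})$. By the additive form of Hilbert's Theorem 90, there is a meromorphic function $\phi$ on $\widetilde X_Q$ (that is, a function defined at the generic point) with
\begin{equation}\label{eq_phi}
\langle\delta\rangle\phi=\phi+\lambda(\delta)\qquad(\delta\in\Delta).
\end{equation}
For each closed point $x$ of $X_Q$, choose a point of $\widetilde X_Q$ above it. The two completed local rings are equal, so $\phi$ gives a Laurent series $\phi_x$ at $x$. If $\eta$ is a differential on $X_Q$ with poles only at the cusps and with no residues, we set
\begin{equation}\label{eq_pairing}
\langle\eta,\fS_\lambda\rangle=-\frac1w\sum_x\Res_x(\phi_x\,\eta)\in A .
\end{equation}
Changing the point above $x$ adds a constant to $\phi_x$. Changing $\phi$ adds a meromorphic function on $X_Q$, which contributes nothing by the residue theorem. So \eqref{eq_pairing} is independent of the choices, and it is $A$-linear in $\eta$ and $\lambda$. For holomorphic $\eta$ it is the pairing of Serre duality, up to the factor $\pm1/w$.

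The same formula without the factor $1/w$ defines the pairing with $\fS$ on $X_0(N)$, using the \'etale $\Z/p^t\Z$-subcovering of $X_1(N)\to X_0(N)$ \cite[II.2]{Maz}. This fixes our sign convention. The construction commutes with automorphisms of $A$, so on forms defined over $\cO/p^t$ it takes values in $\cO/p^t$. Residues are compatible with traces. Hence, if $\lambda$ comes from a lower level, we may replace $\eta$ by its trace to that level. In particular,
\begin{equation}\label{eq_GN}
\langle G_N(h),\fS\rangle=\langle h\cdot V_Ng,\fS_{\log}\rangle ,
\end{equation}
where the right-hand side is computed on $X_N$.

\subsection{Eigenforms}

Let $\fm$ be the maximal ideal attached to $g$ in the abstract Hecke algebra over $A$ generated by the $T_\ell$ for $\ell\nmid dpQ$ and by the diamond operators modulo $d$. After increasing $p_g$, we have the following two facts.
\begin{enumerate}
\item[(a)] $H^0(X,\omega^k(-D))_\fm=A\cdot g$.
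\item[(b)] $H^1(X,\omega^k(-D))_\fm$ is zero if $k\geq2$. If $k=1$, pairing with $g^*$ identifies it with $A$.
\end{enumerate}
Indeed, the corresponding statements over $L$ follow from multiplicity one and Serre duality. (The group $H^1$ is Eisenstein if $k=2$ and zero if $k>2$.) Over $L$, the projector onto the $g$-parts is a polynomial in finitely many Hecke operators. All of this spreads out after inverting finitely many primes. If $p_g$ exceeds the indices of these operators, none of them is excluded by the condition $\ell\nmid pQ$.

Let $\fm_Q$ be obtained from $\fm$ by adjoining $U_N-\alpha_N$ for all $N\mid Q$. The next lemma is standard in the Taylor--Wiles method (compare \cite[\S3]{CG} and \cite[\S6]{Ven}).

\begin{lem}\label{lem_TW}
For $i=0,1$, the trace gives an isomorphism
$$H^i(X_Q,\omega^k(-D))_{\fm_Q}\xrightarrow{\ \sim\ }H^i(X,\omega^k(-D))_\fm .$$
For $i=0$, the left-hand side is free on $f_Q$.
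\end{lem}
\begin{proof}
We remove one prime $N$ at a time. Write $s=s_N$ and $U=U_N$, and let $\langle N\rangle$ be the diamond operator modulo $d$. Pullback followed by trace is multiplication by $N+1=2$. So $s^2=1$, and the cohomology of $X_{Q/N}$ is the subspace fixed by $s$.

Put $U'=sUs$. The identities of correspondences $s=Uw_N$ and $w_N^2=\langle N\rangle^{-1}$ give $UU'=U'U=\langle N\rangle$. They also show that $U+U'$ restricts to $T_N$ on the subspace fixed by $s$. Consider the summand on which $U+U'-a_N$ and $\langle N\rangle-\chi(N)$ are nilpotent. It is the direct sum of the generalised eigenspaces of $U$ for $\alpha_N$ and $\beta_N$, and $s$ exchanges the two. Hence $1+s$ maps the first one isomorphically onto the fixed part of this summand. This proves the isomorphism. The last assertion follows from (a) and \eqref{eq_old}.
\end{proof}

\begin{prop}\label{prop_F}
Let $\lambda:\Delta\to A$ be a homomorphism and let $\psi=1+\eps\lambda$. If $k=1$, assume that $\langle g^*f_Q,\fS_\lambda\rangle=0$. Then there is a cusp form
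$$F=f_Q+\eps f'$$
of weight $k$ on $\widetilde X_Q$ with coefficients in $A[\eps]$, with nebentype $\chi\psi$ and $a_1(F)=1$, which is an eigenform for the $T_\ell$ with $\ell\nmid dpQ$ and the $U_N$ with $N\mid Q$.
\end{prop}
\begin{proof}
Let $\mathcal F$ be the sheaf on $X_Q$ of cusp forms on $\widetilde X_Q$, with coefficients in $A[\eps]$, on which $\Delta$ acts by $\psi$. By \'etale descent there is an exact sequence
$$0\to\omega^k(-D)\xrightarrow{\ \eps\ }\mathcal F\to\omega^k(-D)\to0,$$
whose connecting map is cup product with $\pm\fS_\lambda$. The Hecke correspondences lift to $\widetilde X_Q$ and commute with $\Delta$, so we may localise the long exact sequence at $\fm_Q$.

By Lemma \ref{lem_TW} and (b), the image of $f_Q$ in $H^1$ is zero if $k\geq2$. If $k=1$, it is zero exactly when it pairs to zero with $g^*$, which is our assumption. So $f_Q$ lifts to some $F\in H^0(X_Q,\mathcal F)_{\fm_Q}$, and this module is free of rank one over $A[\eps]$ with basis $F$. Every Hecke operator therefore acts on $F$ by a scalar. The group $(\Z/d\Z)^\times$ has order prime to $p$, so it acts by $\chi$. Finally, we divide $F$ by $a_1(F)\in1+\eps A$.
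\end{proof}

\subsection{Galois representations}

Let $F$ be as in Proposition \ref{prop_F}. Write $\lambda=\sum_{N\mid Q}\lambda_N$ with $\lambda_N:\F_N^\times\to A$. We view $\lambda_N$ as a character of $G_\Q$ through its action on $\mu_N$. Let $P_{\alpha,N},P_{\beta,N}\in M\otimes A$ be the projectors onto the two eigenlines of $\varphi_N$.

\begin{prop}\label{prop_kappa}
There is a cocycle $\kappa:G_\Q\to M\otimes A$ such that $\rho_F=(1+\eps\kappa)\rho$ has the following properties.
\begin{enumerate}
\item[(i)] For $\ell\nmid dpQ$ it is unramified at $\ell$, and $\rho_F(\Frob_\ell)$ has trace $a_\ell(F)$ and determinant $\chi\psi(\ell)\ell^{k-1}$.
\item[(ii)] The restriction of $\kappa$ at $p$ is orthogonal to $H^1_f(\Q_p,M(1))$ for the local pairing defined by the trace form.
\item[(iii)] For $\tau$ in the inertia group at $N\mid Q$, we have $\tr(\kappa(\tau)P_{\alpha,N})=0$ and $\tr(\kappa(\tau)P_{\beta,N})=\lambda_N(\tau)$.
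\end{enumerate}
\end{prop}
\begin{proof}
If $k=1$, multiply $F$ by $E_{p-1}^{p^{t-1}}$, which does not change its eigenvalues. Cusp forms of weight at least two lift to characteristic zero. So in all cases the eigenvalues of $F$ define a homomorphism $\mathbb T\to A[\eps]$, where $\mathbb T$ is a local factor of the $\Z_p$-algebra generated by the $T_\ell$, the $U_N$ and the diamond operators on classical forms of level $\Gamma_1(dQ)$ and some weight $\geq2$. This algebra is reduced, because at most one of the two $N$-stabilisations of a form has its $U_N$-eigenvalue congruent to $\alpha_N$. The residual representation is absolutely irreducible. By Carayol \cite{Car2}, there is therefore a representation $\rho_{\mathbb T}$ over $\mathbb T$ with the usual traces and determinants, and its specialisation $\rho_F$ can be conjugated so as to reduce to $\rho$ modulo $\eps$. This gives (i).

Proof of (ii). The groups $H^1_f(\Q_p,M)$ and $H^1_f(\Q_p,M(1))$ are orthogonal \cite[\S3]{BK}. It is thus enough to show that $\kappa$ comes locally from $H^1_f(\Q_p,M)\otimes A$.

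Suppose that $k\geq2$. Since $p\nmid dQ$ and $p>k$, the finite quotients of $\rho_{\mathbb T}$ are Fontaine--Laffaille at $p$. So $\kappa$ is a Fontaine--Laffaille self-extension of $\rho\otimes A$. The group of such extensions is the cokernel of a map of free modules which commutes with change of coefficients \cite[\S2]{DFG}. Hence $\kappa$ is an $A$-linear combination of reductions of crystalline self-extensions of $\rho$.

Suppose that $k=1$. Calegari and Specter \cite[Theorem 1.1]{CS} prove that the pseudo-representation attached to Katz forms of weight one modulo $p^t$, of level prime to $p$, is unramified at $p$. By residual irreducibility $\rho_F$ is then unramified at $p$. An unramified class lifts to $H^1(\F_p,M)\otimes A$, and $H^1(\F_p,M)\subset H^1_f(\Q_p,M)$.

Proof of (iii). No classical eigenform belonging to $\mathbb T$ is special at $N$, since $N\equiv1$ and $r_N\not\equiv1$ modulo $p$. By local-global compatibility \cite{Car1}, its representation at $N$ is a sum of two characters. One is unramified and sends Frobenius to the eigenvalue of $U_N$. The other agrees on inertia with the nebentype. As $\mathbb T$ is reduced, for a Frobenius lift $\sigma$ at $N$ we obtain
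$$\tr\rho_{\mathbb T}(\tau\sigma)-\tr\rho_{\mathbb T}(\sigma)=(\langle\tau\rangle-1)\,(\tr\rho_{\mathbb T}(\sigma)-U_N).$$
Specialising to $F$ gives $\tr(\kappa(\tau)\varphi_N)=\beta_N\lambda_N(\tau)$. The determinant of $\rho_F$ gives $\tr\kappa(\tau)=\lambda_N(\tau)$. Since $\alpha_N-\beta_N$ is a unit, these two equations imply (iii).
\end{proof}

\subsection{Compatibility with the Tate pairing}

The following lemma accounts for the shape of \eqref{eq_Z}.

\begin{lem}\label{lem_Euler}
Let $\kappa_\ell\in M\otimes A$ be given for $\ell\nmid dpQ$. For $n$ prime to $dpQ$, define $a_n'$ by the formal identity
$$\sum_n(a_n+\eps a_n')n^{-s}=\prod_\ell\det\big(1-(1+\eps\kappa_\ell)\varphi_\ell\,\ell^{-s}\big)^{-1}.$$
Then $\sum_nc(-n)a_n'=\sum_\ell\tr(\kappa_\ell Z_\ell(h))$. Moreover, $\tr Z_\ell(h)=\sum_nc(-n)a_nv_\ell(n)$.
\end{lem}
\begin{proof}
We have
$$\det\big(1-(1+\eps\kappa_\ell)\varphi_\ell T\big)^{-1}=\det(1-\varphi_\ell T)^{-1}\Big(1+\eps\sum_{j\geq1}\tr(\kappa_\ell\varphi_\ell^{\,j})T^j\Big).$$
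Thus $a_n'=\sum a_{n/\ell^j}\tr(\kappa_\ell\varphi_\ell^{\,j})$, summed over the prime powers $\ell^j>1$ dividing $n$. This gives the first formula. For the second, take $\kappa_\ell=1$ at one prime $\ell$ and zero at the others, so that $a_n'=v_\ell(n)a_n$.
\end{proof}

Put $\nu(h)=\sum_n n\otimes c(-n)a_n\in\Q^\times\otimes\cO$. Let $\xi\in\cU$ have divisor $(Z_\ell(h))_\ell$. By Kummer theory, $\tr\xi$ belongs to $\Q^\times\otimes\cO$ and is a unit at $dp$. Such an element is determined by its valuations, so Lemma \ref{lem_Euler} gives
\begin{equation}\label{eq_trace}
\tr\xi=\nu(h).
\end{equation}
For $N\mid Q$ we have $\ord_N\xi=0$. Applying the functionals $m\mapsto\tr(mP_{\alpha,N})$ and $m\mapsto\tr(mP_{\beta,N})$ to $\xi$ gives elements $\xi_{\alpha,N}$ and $\xi_{\beta,N}$ of $\F_N^\times\otimes A$. In that module,
\begin{equation}\label{eq_components}
\xi_{\alpha,N}+\xi_{\beta,N}=\nu(h),\qquad \alpha_N^{-1}\xi_{\alpha,N}+\beta_N^{-1}\xi_{\beta,N}=\red_N(\xi).
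\end{equation}
We extend $\lambda_N$ to $\F_N^\times\otimes A$ by linearity.

\begin{thm}\label{thm_reciprocity}
Let $F$ be as in Proposition \ref{prop_F}, and let $\xi\in\cU$ have divisor $(Z_\ell(h))_\ell$. Then
$$\{h,F\}=\eps\sum_{N\mid Q}\lambda_N(\xi_{\beta,N}).$$
\end{thm}
\begin{proof}
The local invariants of $\kappa\cup\xi\in H^2(\Q,A(1))$ add up to zero. We normalise them so that $\inv_\ell(\theta\cup x)=\theta(\rec_\ell(x))$ for a character $\theta$ and $x\in\Q_\ell^\times$, where $\rec_\ell$ sends uniformisers to arithmetic Frobenius elements.

The invariant at infinity vanishes because $p$ is odd. Those at the primes dividing $d$ vanish because $\xi$ restricts to zero there. The one at $p$ vanishes by Proposition \ref{prop_kappa} (ii).

At a prime $\ell\nmid dpQ$ the cocycle $\kappa$ is unramified, and the invariant is
$$\tr(\kappa(\Frob_\ell)\ord_\ell\xi)=\tr(\kappa(\Frob_\ell)Z_\ell(h)).$$
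By Proposition \ref{prop_kappa} (i) and Lemma \ref{lem_Euler}, these terms add up to $\{h,f'\}$.

At a prime $N\mid Q$, Frobenius acts on the two off-diagonal lines of $M\otimes A$ by $r_N^{\pm1}$. Since $N=1$ in $A$ and $r_N-1$ is a unit, these lines have no local cohomology. So $\kappa$ is locally cohomologous to $\theta_\alpha P_{\alpha,N}+\theta_\beta P_{\beta,N}$ for two characters $\theta_\alpha,\theta_\beta$. By Proposition \ref{prop_kappa} (iii), their restrictions to inertia are $0$ and $\lambda_N$. For $x\in\Z_N^\times$, the element $\rec_N(x)$ lies in inertia and acts on $\mu_N$ by $x^{-1}$. The invariant at $N$ is therefore $-\lambda_N(\xi_{\beta,N})$.

Since $\{h,F\}=\eps\{h,f'\}$, the theorem follows.
\end{proof}

\begin{rem}\label{rem_enough}
For each prime $\ell_0\nmid d$ there is $h\in\cW$ such that, modulo scalar matrices, $Z_\ell(h)$ vanishes for $\ell\neq\ell_0$ and $Z_{\ell_0}(h)$ is a nonzero integer times $\varphi_{\ell_0}$. To see this, let $\pi$ be a polynomial in the $T_\ell$, $\ell\nmid d$, which projects $S_k(d,\chi)$ onto the line spanned by $g$. The functional $f\mapsto a_{\ell_0}(\pi f)-a_{\ell_0}\cdot a_1(\pi f)$ on formal $q$-series is a finite combination of coefficients of index prime to $d$, and it kills $S_k(d,\chi)$. By Serre duality (as in \cite{Bor}), a nonzero integer multiple of it is $\{h,\cdot\}$ for some $h\in\cW$. Now apply the computation of Lemma \ref{lem_Euler} over $\cO[1/p]$, with all $\kappa_\ell$ of trace zero. The series $\sum(a_n+\eps a_n')q^n$ is then a formal eigenform of nebentype $\chi$, so the functional takes the value $\eps\tr(\kappa_{\ell_0}\varphi_{\ell_0})$ on it. The claim follows because the $\kappa_\ell$ are arbitrary.
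\end{rem}

\section{Proof of the main theorem}

For a Taylor--Wiles prime $N$ of level $t$, with a logarithm $\log_N$ and an ordering of the eigenvalues, put
\begin{equation}\label{eq_y}
y_N(h)=-\beta_N^{-1}\langle hf_N,\fS_{\log_N}\rangle=\langle G_N(h),\fS\rangle-\beta_N^{-1}\langle hg,\fS_{\log_N}\rangle .
\end{equation}
The second equality is \eqref{eq_GN}. Since $\alpha_N^{-1}-\beta_N^{-1}$ is a unit, we have the following criterion:
\begin{itemize}
\item[$(*)$] if $y_N(h)$ has the same value for both orderings, then this value is $\langle G_N(h),\fS\rangle$.
\end{itemize}

\subsection{The contribution of the cusps}\label{sec_residues}

\begin{prop}\label{prop_key}
Let $b_N\in A$ be given for $N\mid Q$. If $k=1$, assume that $\sum_{N\mid Q}b_Ny_N(g^*)=0$. Then for every $h\in\cW$ with $n_h<p$ and every $\xi\in\cU$ with divisor $(Z_\ell(h))_\ell$, we have
$$\sum_{N\mid Q}b_N\,y_N(h)=\sum_{N\mid Q}b_N\log_N(\red_N(\xi)).$$
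\end{prop}
\begin{proof}
Put $\lambda_N=b_N(1-r_N)\beta_N^{-1}\log_N$ and $\lambda=\sum_N\lambda_N$. Let $C$ be the unit $\prod_{N\mid Q}(1-r_N)$. We compute $\langle hf_Q,\fS_\lambda\rangle$ in two ways.

First, the class $\fS_{\lambda_N}$ comes from $X_N$. By \eqref{eq_old}, the trace of $hf_Q$ to $X_N$ is $C(1-r_N)^{-1}hf_N$. Hence
\begin{equation}\label{eq_first}
\langle hf_Q,\fS_\lambda\rangle=-C\sum_{N\mid Q}b_N\,y_N(h).
\end{equation}
If $k=1$, this formula for $h=g^*$ shows that the hypothesis of Proposition \ref{prop_F} holds. So in all cases we have an eigenform $F=f_Q+\eps f'$.

The nebentype of $F$ gives $\langle\delta\rangle f'=f'+\lambda(\delta)f_Q$ for $\delta\in\Delta$. The form $f_Q$ is invertible at the generic point, since $a_1(f_Q)=1$. Therefore $\phi=f'/f_Q$ satisfies \eqref{eq_phi}. With this choice we have $\phi\cdot hf_Q=hf'$, which has poles only above the cusp $\infty$ of $X_0(d)$. Lemma \ref{lem_res} gives
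\begin{equation}\label{eq_second}
\eps\,\langle hf_Q,\fS_\lambda\rangle=-\eps\sum_{J\mid Q}\{h,s_Jf'\}=-\sum_{J\mid Q}\{h,s_JF\}.
\end{equation}

Let $\psi_J=1+\eps\sum_{N\mid J}\lambda_N$. By the commutation relations of Atkin--Li \cite[\S1]{AL}, the form $s_JF=U_Jw_JF$ has nebentype $\chi\psi\psi_J^{-2}$, and $T_\ell$ acts on it by $\psi_J(\ell)^{-1}a_\ell(F)$ for $\ell\nmid dpQ$. So for $n$ prime to $dpQ$,
$$a_n(s_JF)=a_1(s_JF)\,\psi_J(n)^{-1}a_n(F).$$
Put $S=\sum_{N\mid Q}\lambda_N(\xi_{\beta,N})$. By Theorem \ref{thm_reciprocity},
$$\{h,s_JF\}=a_1(s_JF)\cdot\eps\Big(S-\sum_{N\mid J}\lambda_N(\nu(h))\Big).$$
Because of the factor $\eps$, we only need $a_1(s_JF)$ modulo $\eps$, and this is $\prod_{N\mid J}(-r_N)$ by \eqref{eq_old}. The sum of these products over all $J$ is $C$. Their sum over the $J$ divisible by a given $N$ is $-Cr_N/(1-r_N)$. Using \eqref{eq_components}, we get
\begin{align*}
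\sum_{J\mid Q}\{h,s_JF\}
&=\eps\,C\sum_{N\mid Q}\lambda_N\Big(\xi_{\beta,N}+\frac{r_N}{1-r_N}(\xi_{\alpha,N}+\xi_{\beta,N})\Big)\\
&=\eps\,C\sum_{N\mid Q}\frac{\beta_N}{1-r_N}\,\lambda_N\big(\alpha_N^{-1}\xi_{\alpha,N}+\beta_N^{-1}\xi_{\beta,N}\big)\\
&=\eps\,C\sum_{N\mid Q}b_N\log_N(\red_N(\xi)).
\end{align*}
Comparing with \eqref{eq_first} and \eqref{eq_second} finishes the proof.
\end{proof}

\subsection{Proof of the main theorem: weight at least two}\label{sec_high}

Let $k\geq2$. We use the following result of Diamond--Flach--Guo \cite{DFG}. Consider the subgroup of $H^1(\Q,\Ad\otimes\Q_p/\Z_p)$ defined by the Bloch--Kato conditions outside $d$, with no condition at the primes dividing $d$. For all but finitely many $\fp$, its length is the valuation at $\fp$ of a nonzero congruence ideal which does not depend on $\fp$, and moreover $H^1_f(\Q,\Ad(1)\otimes\Q_p)=0$. We increase $p_g$ so that both groups vanish.

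\begin{lem}\label{lem_iso}
The divisor map $\cU\to\bigoplus_{\ell\nmid dp}M^{\Frob_\ell=1}$ is an isomorphism.
\end{lem}
\begin{proof}
We have $M=\cO\oplus\Ad$. For the summand $\cO$ this is unique factorization in $\Z$, together with the equality $\Z_\ell^\times\widehat\otimes\,\Z_p=0$ for $\ell\mid d$, which holds since $p>d$. For $\Ad$, Poitou--Tate duality embeds the cokernel in the dual of the Selmer group above, so the map is onto. Its kernel is torsion, because $H^1_f(\Q,\Ad(1)\otimes\Q_p)=0$. Finally, $H^1(\Q,\Ad(1))$ is torsion-free. Otherwise the residual representation would be isomorphic to its cyclotomic twist, and taking determinants would give $p\leq3$.
\end{proof}

Let $\Psi(h)$ be the unique class satisfying \eqref{eq_div}. Proposition \ref{prop_key}, with $Q=N$ and $b_N=1$, gives $y_N(h)=\log_N(\red_N(\Psi(h)))$ for both orderings. By $(*)$, this is \eqref{eq_main}. Theorem \ref{thm_main} is thus established for $k\geq2$.

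\begin{proof}[Proof of Corollary \ref{cor_elliptic}]
Here $\Ad(1)=\mathrm{Sym}^2T_p\mathcal E$. For each $\ell\nmid d$, Flach \cite{Fla} constructs a class $z_\ell\in H^3_{\mathcal M}(\mathcal E\times\mathcal E,\Q(2))$ from the correspondence $T_\ell$ and the modular unit $\Delta(z)/\Delta(\ell z)$. For large $p$, its regulator in $H^1(\Q,\Ad(1))$ is unramified outside $dp\ell$ and lies in $H^1_f$ at $p$. Its residue at $\ell$ is $2\varphi_\ell-a_\ell$ times a nonzero rational number independent of $p$.

Let $v\mid d$ be prime. If $p$ divides neither $v^2-1$ nor the valuation of the Tate period at $v$, then $\Ad/p$ and $\Ad(1)/p$ have no local invariants at $v$. By local duality and the Euler characteristic formula, $H^1(\Q_v,\Ad(1))=0$. So the regulator of $z_\ell$ lies in $\cU$ for large $p$.

By Cayley--Hamilton, the trace zero part of $Z_\ell(h)$ is $2\varphi_\ell-a_\ell$ times a rational number independent of $p$. By Lemma \ref{lem_iso}, the trace zero part of $\Psi(h)$ is therefore the regulator of a fixed rational combination $z_h$ of the $z_\ell$ with $\ell\leq n_h$. By \eqref{eq_trace}, the scalar part of $\Psi(h)$ is $\nu(h)/2$. Since $\tr\varphi_N^{-1}=a_N$ modulo $p^t$, the corollary follows from \eqref{eq_main}.
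\end{proof}

\subsection{Proof of the main theorem: weight one}\label{sec_one}

Let $k=1$ and $\mathcal G=\Gal(E/\Q)$. Choose an integer $m$ divisible by $|\mathcal G|$, by the class number and the discriminant of $E$, and by $\ell^{|\mathcal G|}-1$ for every prime $\ell\mid d$. Enlarge it so that $\rho$ takes values in $\GL_2(R)$ for $R=\cO_L[1/m]$, and so that $u$ is a basis of $(\cO_E^\times\otimes M_2(R))^{\mathcal G}$. We take $p_g\geq m$.

Tensoring with $M_2(R)$ and taking $\mathcal G$-invariants is exact, and it kills the class group of $E$. So there is $\xi_h\in(E^\times\otimes M_2(R))^{\mathcal G}$ which is a unit above $d$ and has valuation $Z_\ell(h)$ at the chosen prime above each $\ell\nmid d$. It does not depend on $\fp$, and we take $\xi_{g^*}=0$. Since $p>n_h$, it is a unit above $p$. The local units of $E$ above $d$ are $p$-divisible, by our choice of $m$. Hence $\xi_h$ and $u$ belong to $\cU$, and the elements of $\cU$ with trivial divisor form the module $\cO\cdot u$.

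Call a Taylor--Wiles prime $N$ of level $t$ \emph{primitive} if $\log_N(\red_N(u))$ is a unit of $\cO/p^t$.

\begin{lem}\label{lem_primitive}
For every $t$ there are infinitely many primitive primes of level $t$.
\end{lem}
\begin{proof}
The matrices $\rho(\sigma)$ span $M/\fp$. So for some $\sigma\in\mathcal G$, the element $u_\sigma=\tr(u\rho(\sigma)^{-1})$ is nonzero in $\cO_E^\times\otimes\cO/\fp$. We have $\tr u=0$, because $\Z^\times\otimes R=0$. Hence $\rho(\sigma)$ is not scalar. As its order is prime to $p$, its eigenvalues are distinct modulo $\fp$. The element $u_\sigma$ is fixed by $\sigma$, so it lies in $\cO_K^\times\otimes\cO/\fp$ for $K=E^{\langle\sigma\rangle}$.

Let $K'=K(\mu_{p^t})$. Since $p$ is unramified in $E$, we have $E\cap K'=K$ and $\mu_p\not\subset K$. The latter fact gives $H^1(\Gal(K'/K),\mu_p)=0$, so $\cO_K^\times/p$ injects into $K'^\times/p$. Let $K''$ be obtained from $K'$ by adjoining the $p$-th roots of the units of $K$. Then $\Gal(K''/K')=\mathrm{Hom}(\cO_K^\times,\mu_p)$. The extensions $K''$ and $EK'$ of $K'$ have coprime degrees. So there is an element of $\Gal(EK''/K')$ which restricts to $\sigma$ on $E$ and whose Kummer character does not kill $u_\sigma$.

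By Chebotarev's theorem, infinitely many degree one primes of $K$ have this element as a Frobenius. All but finitely many of their norms $N$ are primitive Taylor--Wiles primes of level $t$. Here we use that $\red_N(u)$ does not depend on the choice of a prime of $E$ above $N$, as $u$ is $\mathcal G$-invariant.
\end{proof}

Fix a primitive prime $N_0$ of level $t$, with an ordering of its eigenvalues. We first check that $y_{N_0}(g^*)$ is a unit. Suppose that $b\cdot y_{N_0}(g^*)=0$ for some $b\in A$. Apply Proposition \ref{prop_key} with $Q=N_0$, $h=0$ and $\xi=u$. It gives $b\cdot\log_{N_0}(\red_{N_0}(u))=0$, and so $b=0$. An element of $A$ which is not a zero divisor is a unit.

Define $e\in A$ by the equation
\begin{equation}\label{eq_e}
y_{N_0}(h)=\log_{N_0}(\red_{N_0}(\xi_h))+e\cdot\log_{N_0}(\red_{N_0}(u)).
\end{equation}
Let $N\neq N_0$ be any Taylor--Wiles prime of level $t$, with either ordering. Put $b=-y_N(g^*)/y_{N_0}(g^*)$. We apply Proposition \ref{prop_key} with $Q=NN_0$, $b_N=1$ and $b_{N_0}=b$, first to the pair $(0,u)$ and then to the pair $(h,\xi_h)$. Using \eqref{eq_e}, we get
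\begin{align*}
\log_N(\red_N(u))&=-b\cdot\log_{N_0}(\red_{N_0}(u)),\\
y_N(h)-\log_N(\red_N(\xi_h))&=-b\,e\cdot\log_{N_0}(\red_{N_0}(u)).
\end{align*}
Eliminating $b$ gives a value of $y_N(h)$ which does not depend on the ordering at $N$. By $(*)$,
\begin{equation}\label{eq_final}
\langle G_N(h),\fS\rangle=\log_N(\red_N(\xi_h))+e\cdot\log_N(\red_N(u)).
\end{equation}

Equation \eqref{eq_final} at a single primitive prime determines $e$, and shows that $e\in\cO/p^t$. By Lemma \ref{lem_primitive}, $e$ is therefore independent of $N_0$, and \eqref{eq_final} holds for $N=N_0$ as well. A primitive prime of level $t+1$ is also primitive of level $t$, and the pairing commutes with reduction. So the elements $e$ obtained for varying $t$ are compatible, and they define $e_\fp(h)\in\cO$.

The class $\Psi(h)=\xi_h+e_\fp(h)\cdot u$ satisfies \eqref{eq_div} and \eqref{eq_main}. Two such classes differ by a multiple of $u$, which is zero by Lemma \ref{lem_primitive}. For $h=g^*$, equation \eqref{eq_e} shows that $e_\fp(g^*)$ is a unit. This completes the proof of Theorem \ref{thm_main}.

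Corollary \ref{cor_one} follows from \eqref{eq_final}, since the first columns of its two matrices differ by $e$ times their common second column.

\end{document}
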